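\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\title{A sharp bound for acyclic $0$-$1$ matrices:\\
proof of the strong Pettie--Tardos conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $n\times n$ $0$-$1$ matrix avoiding a fixed acyclic pattern
has at most $n2^{O(\sqrt{\log n})}$ ones. This is the strong form of a
conjecture of Pettie and Tardos, and it matches their lower bound up to the
constant in the exponent. The best previous bound, due to Gishboliner and
Li, was $n^{1+O(1/\log\log n)}$. We also obtain the corresponding sharp bound
for rectangular matrices of every shape. In particular, every acyclic
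pattern has a linear extremal function on $n^{1-\varepsilon}\times n$
matrices. Finally, we prove the bound $n^{r-1}2^{O(\sqrt{\log n})}$, again
sharp, for ordered $r$-uniform forests of interval chromatic number $r$.
\end{abstract}

\section{Introduction}

A $0$-$1$ matrix \emph{contains} a pattern $P$ if $P$ can be obtained from it
by deleting rows and columns and changing ones to zeros. Otherwise it
\emph{avoids} $P$. Let $\ex(m,n,P)$ be the largest number of ones in an
$m\times n$ matrix avoiding $P$, and put $\ex(n,P)=\ex(n,n,P)$. The graph of
$P$ has the rows and columns as vertices and the ones as edges. The pattern
is \emph{acyclic} if this graph is a forest. Logarithms are to base $2$, and
$[k]=\{1,\dots,k\}$.

If $P$ is not acyclic, then dense graphs of large girth show that
$\ex(n,P)=\Omega(n^{1+c})$ for some $c>0$. A central problem of the subject
is to determine how large $\ex(n,P)$ can be when $P$ is acyclic.

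\subsection{Previous results}

Many acyclic patterns have a linear extremal function. Examples include
permutation matrices \cite{MT} and Geneson's three-row family \cite{Gen},
which contains Fulek's pattern $L_3$. Geneson and Pettie \cite{GP} recently
determined all linear patterns with five ones.

F\"uredi and Hajnal \cite{FH} asked whether $\ex(n,P)=O(n\log n)$ for every
acyclic $P$, and Pettie \cite{Pet} showed that this fails. Pach and Tardos
\cite{PaT} conjectured the weaker bound $n(\log n)^{O_P(1)}$. Pettie and
Tardos \cite{PeT} refuted that conjecture by proving
\begin{equation}\label{eq:S0}
\ex(n,S_0)\ge n2^{\sqrt{\log n}-O(\log\log n)},
\qquad
S_0=\begin{pmatrix}1&0&1&0\\1&0&0&1\\0&1&0&1\end{pmatrix}.
\end{equation}
They conjectured \cite[Conjecture~4.1]{PeT} that every acyclic $P$ satisfies
\[
\ex(n,P)\le n^{1+o(1)}\quad\text{(weak form)},
\qquad
\ex(n,P)\le n2^{O_P(\sqrt{\log n})}\quad\text{(strong form)}.
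\]

Kor\'andi, Tardos, Tomon and Weidert \cite{KTTW} had proved a bound
$n2^{O((\log n)^{1-c_P})}$, with $c_P>0$, for a restricted class of acyclic
patterns, and the bound $n2^{O(\sqrt{\log n})}$ for $S_0$. Kucheriya and
Tardos \cite{KT} proved $n2^{O(\sqrt{\log n})}$ for the analogous problem on
edge-ordered graphs, but their result has not led to a bound for matrices.
In September 2026, Gishboliner and Li \cite{GL} settled the weak form by
proving
\[
\ex(n,P)\le n2^{O_P(\log n/\log\log n)}.
\]
This is the best previous bound valid for all acyclic patterns; see also
the account in \cite{GP}.

\subsection{New results}

We prove the strong form.

\begin{theorem}\label{thm:square}
Let $P$ be an acyclic pattern with $k$ rows and columns in total. For every
$n\ge2$,
\[
\ex(n,P)\le 2n\,(4k)^{\lceil 16k^{3/2}\sqrt{\log n}\,\rceil}.
\]
In particular, $\ex(n,P)\le n2^{O_P(\sqrt{\log n})}$.
\end{theorem}

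By \eqref{eq:S0}, the order $\sqrt{\log n}$ of the exponent is best possible.
The constant multiplying it must depend on $P$ \cite{PeT}. Our constant is
polynomial in $k$, so the bound is $n^{1+o(1)}$ even for patterns as large as
$k=(\log n)^{1/3}/\log\log n$.

The method is sharp for every shape of matrix. For $2\le m\le n$, put
\[
\Phi(m,n)=\min\Bigl\{\sqrt{\log n},\ \frac{\log n}{\log(n/m)}\Bigr\},
\]
where the second term is $+\infty$ if $m=n$.

\begin{theorem}\label{thm:rect}
For every acyclic pattern $P$ there is a constant $C_P$ such that
\[
\ex(m,n,P)\le n2^{C_P\Phi(m,n)}\qquad\text{for all }2\le m\le n.
\]
In the same range, $\ex(m,n,S_0)\ge n2^{\Phi(m,n)/20-2}$.
\end{theorem}

The lower bound is the construction of \cite{PeT} with different parameters.
The upper bound shows that an acyclic pattern can behave superlinearly only
on nearly square matrices.

\begin{corollary}\label{cor:linear}
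A pattern $P$ is acyclic if and only if
$\ex(\lfloor n^{1-\varepsilon}\rfloor,n,P)=O(n)$ for every fixed
$\varepsilon\in(0,1)$. For acyclic $P$ the implied constant is at most
$2^{C_P/\varepsilon}$.
\end{corollary}

Our last result concerns hypergraphs with a linearly ordered vertex set. An
$r$-uniform hypergraph $\mathcal F$ is a \emph{forest} if its edges can be
listed as $e_1,e_2,\dots$ so that for each $j>1$ there is $j'<j$ with
$e_j\cap(e_1\cup\dots\cup e_{j-1})\subseteq e_{j'}$. It has \emph{interval
chromatic number} $r$ if it has an edge and its vertex set splits into $r$
intervals, each meeting every edge exactly once. Let $\ex_<(n,\mathcal F)$ be
the largest number of edges in an ordered $r$-uniform hypergraph on $n$
vertices with no order-preserving copy of $\mathcal F$.

\begin{theorem}\label{thm:hyper}
Let $r\ge2$, and let $\mathcal F$ be an ordered $r$-uniform forest of
interval chromatic number $r$. Then
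$\ex_<(n,\mathcal F)\le n^{r-1}2^{O_{\mathcal F}(\sqrt{\log n})}$.
\end{theorem}

F\"uredi, Jiang, Kostochka, Mubayi and Verstra\"ete
\cite[Conjecture~B]{FJKMV} had conjectured the bound
$n^{r-1}(\log n)^{O(1)}$. For every $r\ge2$, the appendix of \cite{PeT} gives
a counterexample with extremal function $n^{r-1}2^{\Omega(\sqrt{\log n})}$.
Thus Theorem~\ref{thm:hyper} is best possible for every $r$, up to the
constant in the exponent.

\subsection{The method}

We follow the entropy strategy of Gishboliner and Li \cite{GL}. One looks for
a random $1$-entry, together with ordered labels for its row and its column,
such that the row label is almost uniform given the column and the column
label is almost uniform given the row. A tree can then be embedded. The use
of the chain rule along nested partitions also appears in \cite{GL}. That
proof treats the two directions one after the other, which costs a double
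exponential in the parameters.

We treat both directions at once. Choose a random $1$-entry. Split the ones
of its column into $K$ equal consecutive groups, split each group again, and
continue for $h$ levels. At a random level, the index of the group containing
the entry is exactly uniform. This index is the row label, and the column
label is defined symmetrically. The construction needs $K^h$ ones in every
nonempty row and column.

Different columns are split differently, so their labels cannot be compared
directly. We therefore record one integer, a \emph{marker}, in the range of
each of the $K$ groups. When two columns have the same markers, labels that
differ by at least two determine the order of the corresponding rows.

Conditioning on the markers in one direction biases the label in the other
direction. The main new point is that this bias is very small if the markers
are chosen to be divisible by large powers of two. The information they carry
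is then controlled by the logarithm of the ratio of interval lengths at
consecutive levels. These logarithms telescope, so a random level costs
$O(K(\log n)/h)$ bits. This information is in turn spread over the $h$ levels
in the other direction. The bias is therefore $O(K(\log n)/h^2)$, which is
small once $h$ is a large multiple of $\sqrt{\log n}$.

\section{A minimum degree theorem}\label{sec:setup}

The proof is the same in every dimension $r\ge2$. A reader interested only in
matrices may take $r=2$ throughout.

An $r$-dimensional pattern is a set $P\subseteq[k_1]\times\dots\times[k_r]$.
Its \emph{order} is $k=k_1+\dots+k_r$. A set $E\subseteq\mathbb Z^r$
\emph{contains} $P$ if there are strictly increasing maps
$\varphi_i:[k_i]\to\mathbb Z$ such that
$(\varphi_1(p_1),\dots,\varphi_r(p_r))\in E$ for every $p\in P$.

We call $P$ a \emph{tight tree} if the following two conditions hold.
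\begin{itemize}
\item For each $i$, every element of $[k_i]$ is the $i$th coordinate of some
point of $P$.
\item The points can be listed so that every point $p$ other than the first
has an earlier point $\hat p$, its \emph{parent}, and a \emph{direction}
$d(p)\in[r]$ with this property: $p$ and $\hat p$ differ only in coordinate
$d(p)$, and no earlier point agrees with $p$ in that coordinate.
\end{itemize}
The first point is the \emph{root}, denoted by $o$. Every other point
introduces exactly one new coordinate value, so there are $k-r$ non-root
points. For $r=2$, a matrix whose graph is a tree is a tight tree: list the
edges so that every initial segment is connected.

A \emph{line in direction $i$} is a set obtained by fixing all coordinates
except the $i$th. For a tuple $z=(z_1,\dots,z_r)$, write
$z_{-i}=(z_j)_{j\ne i}$.

\begin{theorem}\label{thm:degree}
Let $P$ be an $r$-dimensional tight tree of order $k$, and put $K=2rk$. Let
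$N\ge2$ and $h_1,\dots,h_r\ge1$ be integers with
\begin{equation}\label{eq:hh}
h_ih_j\ge128\,r(r-1)k^3\log N\qquad\text{for all }i\ne j.
\end{equation}
Let $E\subseteq\{0,\dots,N-1\}^r$ be nonempty. Suppose that, for each $i$,
every line in direction $i$ that meets $E$ contains at least $K^{h_i}$ points
of $E$. Then $E$ contains $P$.
\end{theorem}

We prove this in Sections~\ref{sec:labels} and~\ref{sec:embed}. There we keep
the notation of the theorem and put $L=\log N$. Since $k\ge r\ge2$ and
$K^{h_i}\le N$, we have
\begin{equation}\label{eq:rho}
L/h_i\ge\log K\ge3.
\end{equation}

We write $H$ for Shannon entropy and $I$ for mutual information, and apply
them only to random variables with finitely many values. Besides the chain
rule, subadditivity, and the fact that conditioning does not increase
entropy, we use two standard inequalities. The first is Gibbs' inequality:
if $q_y(z)\ge0$ and $\sum_zq_y(z)\le1$ for every $y$, then
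\begin{equation}\label{eq:gibbs}
H(Z\mid Y)\le\EE\log\frac1{q_Y(Z)}.
\end{equation}
The second says that for probability distributions $\mu$ and $\nu$,
\begin{equation}\label{eq:hellinger}
\sum_z\Bigl(\sqrt{\mu(z)}-\sqrt{\nu(z)}\Bigr)^2
\le\sum_z\mu(z)\log\frac{\mu(z)}{\nu(z)}.
\end{equation}
With natural logarithms, \eqref{eq:hellinger} follows by applying
$-\ln x\ge1-x$ to $x=\sqrt{\nu(z)/\mu(z)}$. Changing to base $2$ does not
decrease the right side.

\section{Labels and markers}\label{sec:labels}

\subsection{The construction}

Let $\lambda$ be a line in direction $i$ that meets $E$, and put
\[
S_\lambda=\bigcup_{x\in E\cap\lambda}[x_i,x_i+1)\subseteq[0,N).
\]
This set has Lebesgue measure $|E\cap\lambda|\ge K^{h_i}$. For every word $w$
over $[K]$ of length at most $h_i$, we define a half-open real interval
$J^\lambda_w$. The empty word receives $[0,N)$. If $w$ has length less than
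$h_i$, partition $J^\lambda_w$ into half-open intervals
\[
J^\lambda_{w1}<J^\lambda_{w2}<\dots<J^\lambda_{wK}
\]
that meet $S_\lambda$ in sets of equal measure. Fix these choices for every
line.

Each of these intervals $J$ meets $S_\lambda$ in measure at least $1$, so its
length satisfies $1\le|J|\le N$. Define its \emph{scale} by
\[
s(J)=\lfloor\log|J|\rfloor\in\{0,\dots,\lfloor L\rfloor\}.
\]
Since $|J|\ge2^{s(J)}$, the interval contains an integer multiple of
$2^{s(J)}$. Let $c(J)$, the \emph{marker} of $J$, be the least one. Every
marker is an integer.

Now choose the following, all independently:
\begin{itemize}
\item a uniformly random point $X=(X_1,\dots,X_r)$ of $E$;
\item for each $i$, a uniformly random real number $U_i\in[0,1)$;
\item for each $i$, a uniformly random level $T_i\in[h_i]$.
\end{itemize}
Fix $i$, and let $\lambda$ be the line through $X$ in direction $i$. It is
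determined by $X_{-i}$. Let $D_i\in[K]^{h_i}$ be the word with
$X_i+U_i\in J^\lambda_{D_i}$. Given $X_{-i}$, the number $X_i+U_i$ is uniform
on $S_\lambda$. Hence
\begin{equation}\label{eq:uniform}
\text{given $X_{-i}$, the word $D_i$ is uniform on $[K]^{h_i}$.}
\end{equation}
Let $W_i$ be the word formed by the first $T_i-1$ letters of $D_i$, and let
the \emph{label} $A_i\in[K]$ be the next letter. Note that $W_i$ determines
$T_i$. Put
\[
M_i=\bigl(c(J^\lambda_{W_i1}),\dots,c(J^\lambda_{W_iK})\bigr),
\qquad
R_i=(M_i,A_i).
\]
The tuple $M_i$ is a function of $(X_{-i},W_i)$. The word $D_i$ is a function
of $(X,U_i)$, and $R_i$ is a function of $(X,U_i,T_i)$.

\begin{lemma}\label{lem:order}
If $M_i=(c_1,\dots,c_K)$, then $c_b\le X_i$ for every $b<A_i$, and $X_i<c_b$
for every $b>A_i$.
\end{lemma}

\begin{proof}
We have $X_i+U_i\in J^\lambda_{W_iA_i}$ and $c_b\in J^\lambda_{W_ib}$. If
$b>A_i$, then $X_i\le X_i+U_i<c_b$. If $b<A_i$, then $c_b<X_i+U_i<X_i+1$, and
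$c_b$ is an integer.
\end{proof}

\subsection{The markers carry little information}

\begin{lemma}\label{lem:cost}
For every $i$,
\[
H(R_i\mid X_i)-H(R_i\mid X)\le\frac{4KL}{h_i}.
\]
\end{lemma}

\begin{proof}
We drop the index $i$ from $h,U,T,D,W,A,M,R$, and the superscript $\lambda$
from the intervals. Write $M=(c_1,\dots,c_K)$, and put
\[
s=s(J_W),\qquad g_a=s(J_W)-s(J_{Wa})\quad(a\in[K]).
\]
Then $0\le g_a\le s$.

\emph{Step 1: the scales telescope.} Given $(X_{-i},W)$, the numbers $g_a$
are fixed, and $A$ is uniform by \eqref{eq:uniform}. Thus
$\EE\sum_ag_a=K\,\EE g_A$. Let $s_t$ be the scale of the interval indexed by
the first $t$ letters of $D$. Then $g_A=s_{T-1}-s_T$, and $T$ is independent
of $(s_0,\dots,s_h)$. Therefore
\begin{equation}\label{eq:telescope}
\EE\sum_{a=1}^Kg_a
=\frac Kh\,\EE\sum_{t=1}^h(s_{t-1}-s_t)
=\frac Kh\,\EE(s_0-s_h)\le\frac{KL}h.
\end{equation}

\emph{Step 2: an upper bound on $H(R\mid X_i)$.} Both $c_a$ and $X_i+U$ lie
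in $J_W$, whose length is less than $2^{s+1}$. Since $c_a$ is an integer, it
follows that
\[
X_i-2^{s+1}<c_a\le X_i+2^{s+1}.
\]
Also, $c_a$ is a multiple of $2^{s-g_a}$. So, given $X_i$, $s$ and $g_a$,
there are at most $2^{g_a+2}$ possibilities for $c_a$.

For a fixed value of $X_i$, give each possible value of the tuple
$(s,A,g_1,c_1,\dots,g_K,c_K)$ the weight
\[
\frac1{(L+1)K}\prod_{a=1}^K2^{-(g_a+1)}\,2^{-(g_a+2)}.
\]
These weights have sum at most $1$, as one sees by summing first over the
$c_a$, then over the $g_a$, and then over $A$ and $s$. The tuple determines
$R$. By \eqref{eq:gibbs} and \eqref{eq:telescope},
\begin{equation}\label{eq:upper}
H(R\mid X_i)\le\log(L+1)+\log K+3K+\frac{2KL}h.
\end{equation}

\emph{Step 3: a lower bound on $H(R\mid X)$.} The interval $J_W$ contains all
of $c_1,\dots,c_K$, and none of the intervals $J_{Wa}$ does. So $W$ is the
longest word whose interval contains all these markers. Hence $(X,R)$
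determines $W$, and therefore $T$. It follows that
\begin{equation}\label{eq:lower}
H(R\mid X)\ge H(T\mid X)=\log h.
\end{equation}

Put $\rho=L/h$. By \eqref{eq:rho}, we have $\log K\le\rho$, $3K\le K\rho$,
and $\log((L+1)/h)\le\log(\rho+1)\le\rho$. Subtracting \eqref{eq:lower} from
\eqref{eq:upper} gives the bound $(3K+2)\rho\le4K\rho$.
\end{proof}

\subsection{The labels are almost uniform}

For $i\in[r]$, put
\[
F_i=(X_{-i},M_i,R_{-i}).
\]
Thus $F_i$ records all the markers $M_1,\dots,M_r$, all coordinates except
$X_i$, and all labels except $A_i$. For example, if $r=2$, then $F_1$
consists of $X_2$, $M_1$, $M_2$ and $A_2$. Set
\[
\eta=\frac1{16k^2}.
\]

\begin{lemma}\label{lem:balanced}
For every $i$, we have $H(A_i\mid F_i)\ge\log K-\eta$.
\end{lemma}

\begin{proof}
Write $D_{i,t}$ for the $t$th letter of $D_i$. The variable $F_i$ is a
function of $(X_{-i},W_i,R_{-i})$, and $T_i$ is independent of
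$(X,D_i,R_{-i})$. By the chain rule and \eqref{eq:uniform},
\begin{align*}
H(A_i\mid F_i)
&\ge H(A_i\mid X_{-i},W_i,R_{-i})\\
&=\frac1{h_i}\sum_{t=1}^{h_i}
H(D_{i,t}\mid X_{-i},D_{i,1},\dots,D_{i,t-1},R_{-i})\\
&=\frac1{h_i}H(D_i\mid X_{-i},R_{-i})\\
&=\log K-\frac1{h_i}I(D_i;R_{-i}\mid X_{-i}).
\end{align*}
Given $X$, the variables $D_i$ and $R_j$ $(j\ne i)$ are mutually independent,
because they are functions of $U_i$ and of the pairs $(U_j,T_j)$,
respectively. Hence
\begin{align*}
I(D_i;R_{-i}\mid X_{-i})
&=H(R_{-i}\mid X_{-i})-H(R_{-i}\mid X_{-i},D_i)\\
&\le\sum_{j\ne i}H(R_j\mid X_j)-H(R_{-i}\mid X,D_i)\\
&=\sum_{j\ne i}\bigl(H(R_j\mid X_j)-H(R_j\mid X)\bigr).
\end{align*}
Lemma~\ref{lem:cost} and \eqref{eq:hh} now give
\[
\log K-H(A_i\mid F_i)\le\sum_{j\ne i}\frac{4KL}{h_ih_j}
\le\frac{(r-1)\cdot8rk}{128\,r(r-1)k^3}=\eta.\qedhere
\]
\end{proof}

\section{Embedding the tree}\label{sec:embed}

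Let $\Omega$ be the finite set of values that $(X,R_1,\dots,R_r)$ takes with
positive probability. We regard $X$, $M_i$, $F_i$ and $A=(A_1,\dots,A_r)$ as
functions on the probability space $\Omega$.

The next lemma plays the role of the branching random walk lemma of
\cite{GL}. We use a different argument, which needs $\eta$ to be only
polynomially small in $k$.

\begin{lemma}\label{lem:embed}
There are a vector $\theta\in\{0,\dots,K-2k\}^r$ and outcomes
$\omega_p\in\Omega$, one for each $p\in P$, such that
\begin{enumerate}
\item[(a)] $A(\omega_p)=2p+\theta$ for every $p\in P$;
\item[(b)] $F_{d(p)}(\omega_p)=F_{d(p)}(\omega_{\hat p})$ for every $p\ne o$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in[K]^r$ and $B\subseteq\Omega$, put
\[
\|B\|_a=\sqrt{K^r\,\PP(B\cap\{A=a\})}.
\]
This quantity is monotone and subadditive in $B$.

\emph{Step 1: changing one label.} For $a\in[K]^r$ and $i\in[r]$, define two
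vectors, indexed by the values $f$ of $F_i$:
\[
u_{a,i}(f)=\sqrt{K^r\,\PP(A=a,\ F_i=f)},
\qquad
v_{a,i}(f)=\sqrt{K^{r-1}\,\PP(A_{-i}=a_{-i},\ F_i=f)}.
\]
Let $\delta_i(a)$ be the Euclidean distance between them. Since $F_i$
determines $A_{-i}$, inequality \eqref{eq:hellinger} and
Lemma~\ref{lem:balanced} give
\begin{align}
\frac1{K^r}\sum_{a}\delta_i(a)^2
&=\sum_{b\in[K]}\sum_f
\Bigl(\sqrt{\PP(A_i=b,\ F_i=f)}-\sqrt{\PP(F_i=f)/K}\Bigr)^2\notag\\
&\le\log K-H(A_i\mid F_i)\le\eta.\label{eq:deltai}
\end{align}

Suppose that $a$ and $a'$ differ only in coordinate $i$, so that
$v_{a,i}=v_{a',i}$. Suppose also that $B$ is determined by $F_i$, say
$B=\{F_i\in\Psi\}$. Then $\|B\|_a$ is the Euclidean norm of the restriction
of $u_{a,i}$ to $\Psi$, and similarly for $a'$. The triangle inequality gives
\begin{equation}\label{eq:switch}
\|B\|_a\le\|B\|_{a'}+\delta_i(a)+\delta_i(a').
\end{equation}

Put also $\delta_0(a)=\bigl|\,\|\Omega\|_a-1\bigr|$. Since
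$H(A)\ge\sum_iH(A_i\mid A_{-i})\ge\sum_iH(A_i\mid F_i)$, another application
of \eqref{eq:hellinger} gives
\begin{equation}\label{eq:delta0}
\frac1{K^r}\sum_a\delta_0(a)^2\le r\log K-H(A)\le r\eta.
\end{equation}

\emph{Step 2: choosing the shift.} Choose $\theta$ uniformly from
$\{0,\dots,K-2k\}^r$, and put $a(p)=2p+\theta$. Each $a(p)$ is uniform on a
subset of $[K]^r$ of size
\[
(K-2k+1)^r\ge(1-1/r)^rK^r\ge K^r/4.
\]
By \eqref{eq:deltai}, \eqref{eq:delta0} and the Cauchy--Schwarz inequality,
$\EE_\theta\,\delta_i(a(p))\le2\sqrt\eta$ for $i\in[r]$, and
$\EE_\theta\,\delta_0(a(p))\le2\sqrt{r\eta}$. For $p\ne o$, put
\[
\gamma_p=\delta_{d(p)}(a(p))+\delta_{d(p)}(a(\hat p)).
\]
There are $k-r$ non-root points, so
\[
\EE_\theta\Bigl(\delta_0(a(o))+\sum_{p\ne o}\gamma_p\Bigr)
\le\bigl(2\sqrt r+4(k-r)\bigr)\sqrt\eta<4k\sqrt\eta=1.
\]
Fix $\theta$ for which the expression inside the expectation is less than
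$1$. Then
\begin{equation}\label{eq:budget}
\sum_{p\ne o}\gamma_p<1-\delta_0(a(o))\le\|\Omega\|_{a(o)}.
\end{equation}

\emph{Step 3: working up from the leaves.} Define sets $G_p\subseteq\Omega$
recursively, starting from the points without children. An outcome $\omega$
belongs to $G_p$ if $A(\omega)=a(p)$ and, for every child $q$ of $p$, some
$\omega'\in G_q$ satisfies $F_{d(q)}(\omega')=F_{d(q)}(\omega)$. It suffices
to prove that $G_o$ is nonempty, since we can then choose the outcomes
$\omega_p\in G_p$ from the root downwards.

Put $\beta_p=\|\Omega\setminus G_p\|_{a(p)}$. For $q\ne o$, let
\[
B_q=\{\omega\in\Omega:F_{d(q)}(\omega)\notin F_{d(q)}(G_q)\}.
\]
This event is determined by $F_{d(q)}$ and is disjoint from $G_q$. The
vectors $a(q)$ and $a(\hat q)$ differ only in coordinate $d(q)$. Hence
\eqref{eq:switch} gives
\[
\|B_q\|_{a(\hat q)}\le\|B_q\|_{a(q)}+\gamma_q\le\beta_q+\gamma_q.
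\]
Every outcome outside $G_p$ with $A=a(p)$ lies in $B_q$ for some child $q$ of
$p$. By subadditivity,
\[
\beta_p\le\sum_{q:\ \hat q=p}(\beta_q+\gamma_q).
\]
Induction from the leaves gives $\beta_o\le\sum_{q\ne o}\gamma_q$. By
\eqref{eq:budget}, $\|\Omega\setminus G_o\|_{a(o)}<\|\Omega\|_{a(o)}$, so
$G_o$ is nonempty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Take $\theta$ and the outcomes $\omega_p$ from Lemma~\ref{lem:embed}. By (b),
the points $X(\omega_p)$ and $X(\omega_{\hat p})$ of $E$ agree outside
coordinate $d(p)$. In that coordinate, $p$ has a value that no earlier point
of $P$ has. Going through $P$ in order, we therefore obtain well-defined maps
$\varphi_i:[k_i]\to\mathbb Z$ with
\[
X(\omega_p)=(\varphi_1(p_1),\dots,\varphi_r(p_r))\qquad\text{for all }p\in P.
\]
It remains to check that each $\varphi_i$ is strictly increasing.

Every $F_j$ records all the markers. So (b) implies that $M_i(\omega_p)$ is
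the same tuple $(c_1,\dots,c_K)$ for all $p\in P$. Let $x<y$ be elements of
$[k_i]$, and choose $p,q\in P$ with $p_i=x$ and $q_i=y$. By (a), the index
$b=2x+1+\theta_i$ satisfies $A_i(\omega_p)<b<A_i(\omega_q)$.
Lemma~\ref{lem:order} gives
\[
\varphi_i(x)=X_i(\omega_p)<c_b\le X_i(\omega_q)=\varphi_i(y).\qedhere
\]
\end{proof}

\section{The extremal bounds}

\begin{corollary}\label{cor:count}
Let $P$, $K$, $N$ and $h_1,\dots,h_r$ be as in Theorem~\ref{thm:degree}, and
let $n_1,\dots,n_r\le N$. If $E\subseteq\prod_i\{0,\dots,n_i-1\}$ does not
contain $P$, then
\[
|E|\le\sum_{i=1}^rK^{h_i}\prod_{j\ne i}n_j.
\]
\end{corollary}

\begin{proof}
As long as some line, say in direction $i$, contains at least one but fewer
than $K^{h_i}$ of the remaining points, delete those points. By
Theorem~\ref{thm:degree}, this process deletes all of $E$. Each line is used
at most once, and $\prod_{j\ne i}n_j$ lines in direction $i$ meet the box.
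\end{proof}

\subsection{Matrices}

Let $P$ be an acyclic pattern with $k$ rows and columns in total. Every
forest in a complete bipartite graph extends to a spanning tree, and adding
ones to $P$ does not decrease its extremal function. Corollary~\ref{cor:count}
with $r=2$ therefore gives, for $2\le m\le n$ and positive integers $h,h'$,
\begin{equation}\label{eq:tradeoff}
\ex(m,n,P)\le(4k)^hm+(4k)^{h'}n
\qquad\text{whenever }hh'\ge256k^3\log n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Take $m=n$ and $h=h'=\lceil16k^{3/2}\sqrt{\log n}\,\rceil$ in
\eqref{eq:tradeoff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Put $L=\log n$, $\Delta=\log(n/m)$ and $\Phi=\Phi(m,n)$. Then $\Phi\ge1$ and
\begin{equation}\label{eq:Phi}
\max\{\Phi^2,\Delta\Phi\}=L.
\end{equation}

\emph{Upper bound.} With $K=4k$, take
\[
h=\Bigl\lceil\frac{\Delta+\Phi}{\log K}\Bigr\rceil,
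\qquad
h'=\lceil256k^3\Phi\log K\rceil.
\]
By \eqref{eq:Phi}, $hh'\ge256k^3L$. Also
$K^hm\le K2^{\Delta+\Phi}m=K2^\Phi n$ and $K^{h'}=2^{O_P(\Phi)}$. The bound
follows from \eqref{eq:tradeoff}.

\emph{Lower bound.} We use a submatrix of the Pettie--Tardos construction
\cite{PeT}, and include the proof of avoidance for completeness. For positive
integers $q$ and $b$, index the rows by pairs $(s,y)\in[q]\times[3q]^b$ and
the columns by pairs $(x,z)\in[2q]^b\times\{0,1\}^b$. Order both
lexicographically. Put a one in row $(s,y)$ and column $(x,z)$ if $y=x+sz$.
The matrix has $m_0=q(3q)^b$ rows and $n_0=(4q)^b$ columns. Every column has
exactly $q$ ones, one for each value of $s$. If two columns have ones in the
same row $(s,y)$, then their $x$-parts differ by $0$ or $\pm s$ in each
coordinate.

Suppose that there is a copy of $S_0$ in rows $(s_j,y^j)$, $j\in[3]$, and
columns $(x^j,z^j)$, $j\in[4]$, listed in increasing order. Consecutive rows
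of $S_0$ share a column, so $s_1<s_2<s_3$. The second row gives
$x^1+s_2z^1=x^4+s_2z^4$. The two columns are distinct, so $x^1\ne x^4$. Let
$t$ be the first coordinate in which these vectors differ. Then
\[
x^1_t\le x^2_t\le x^3_t\le x^4_t=x^1_t+s_2.
\]
The third row gives $x^4_t-x^2_t\in\{0,s_3\}$. Since $s_3>s_2$, we get
$x^2_t=x^3_t=x^4_t$. The first row now gives
$s_2=x^3_t-x^1_t\in\{0,s_1\}$, a contradiction. So the matrix avoids $S_0$.

If $\Phi<40$, a single row of ones proves the lower bound. Otherwise take
\[
q=2^{\lfloor\Phi/20\rfloor},\qquad b=\lceil3(\Delta+\log q)\rceil.
\]
Since $(3/4)^3<1/2$, we have $m_0/n_0=q(3/4)^b\le2^{-\Delta}=m/n$. Moreover,
$b\le3\Delta+\Phi$ and $\log(4q)\le\Phi/10$. By \eqref{eq:Phi},
$\log n_0\le4L/10$, so $n_0\le n$. Hence $\lfloor n/n_0\rfloor$ copies of the
matrix fit, as diagonal blocks, in an $m\times n$ matrix whose other entries
are zero. This matrix avoids $S_0$ because the graph of $S_0$ is connected.
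It has at least $qn/2\ge n2^{\Phi/20-2}$ ones.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Let $m=\lfloor n^{1-\varepsilon}\rfloor$, with $n$ large. Then
$\Phi(m,n)\le1/\varepsilon$, so Theorem~\ref{thm:rect} gives the bound for
acyclic $P$. If $P$ has a cycle, then
$\ex(m,n,P)=\Omega(m^{1+c})$ for some $c=c(P)>0$, by padding the matrix of a
dense bipartite graph of large girth with zero columns. This is superlinear
in $n$ when $(1-\varepsilon)(1+c)>1$.
\end{proof}

\subsection{Ordered graphs and hypergraphs}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $V_1<\dots<V_r$ be the intervals of $\mathcal F$. Identify $V_i$ with
$[k_i]$, so that the edges become points of $[k_1]\times\dots\times[k_r]$.

We first extend $\mathcal F$ to a tight tree $P$ on the same vertices. Start
with $e_1$, and process the edges in the order given by the definition of a
forest. When $e_j$ is processed, no vertex of $e_j\setminus e_{j'}$ has
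appeared yet. Pass from $e_{j'}$ to $e_j$ by changing one coordinate at a
time, and add all the points encountered. Each step introduces a new vertex.
Finally, for each isolated vertex, add the point obtained by substituting it
into $e_1$. The result is a tight tree $P$ of order $k=|V(\mathcal F)|$.

Let $\mathcal G$ be an ordered $r$-uniform hypergraph on $\{0,\dots,n-1\}$,
$n\ge2$, with no copy of $\mathcal F$. Write the vertices in binary with
$\lceil\log n\rceil$ digits. The \emph{type} of an edge $x_1<\dots<x_r$ is
$(t_1,\dots,t_{r-1})$, where $t_i$ is the length of the longest common prefix
of $x_i$ and $x_{i+1}$. There are at most $\lceil\log n\rceil^{r-1}$ types.
Let $E$ be the set of edges of one type, regarded as increasing $r$-tuples.

Suppose that $E$ contains $P$, and fix $i<r$. A point of the copy and its
parent differ in only one coordinate, so they agree in coordinate $i$ or in
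coordinate $i+1$. Hence the common prefix of $x_i$ and $x_{i+1}$ is the same
word for all points $x$ of the copy. This word is followed by $0$ in $x_i$
and by $1$ in $x_{i+1}$. So the image of $V_i$ lies entirely before the image
of $V_{i+1}$. As this holds for every $i<r$, we obtain an order-preserving
copy of $\mathcal F$ in $\mathcal G$, a contradiction.

Thus $E$ does not contain $P$. Apply Corollary~\ref{cor:count} with $N=n$ and
every $h_i$ equal to $h=\lceil\sqrt{128\,r(r-1)k^3\log n}\,\rceil$, and sum
over the types. The number of edges of $\mathcal G$ is at most
\[
\lceil\log n\rceil^{r-1}\,r\,(2rk)^h\,n^{r-1}
=n^{r-1}2^{O_{\mathcal F}(\sqrt{\log n})}.\qedhere
\]
\end{proof}

\section{Remaining questions}

Let $C(k)$ be the maximum, over acyclic patterns $P$ with $k$ rows and
columns in total, of
\[
\limsup_{n\to\infty}\frac{\log(\ex(n,P)/n)}{\sqrt{\log n}}.
\]
Pettie and Tardos \cite{PeT} showed that $C(k)$ is unbounded.
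Theorem~\ref{thm:square} shows that $C(k)=O(k^{3/2}\log k)$. Its true growth
rate is open. Our results also leave open which acyclic patterns satisfy
$\ex(n,P)\le n(\log n)^{O(1)}$, and they do not address the separate
conjecture of Pettie and Tardos on linear light patterns
\cite[Conjecture~4.2]{PeT}, studied in \cite{Gen,GP}.

\begin{thebibliography}{99}

\bibitem{FH}
Z.~F\"uredi and P.~Hajnal,
Davenport--Schinzel theory of matrices,
\emph{Discrete Math.} 103 (1992), 233--251.

\bibitem{FJKMV}
Z.~F\"uredi, T.~Jiang, A.~Kostochka, D.~Mubayi and J.~Verstra\"ete,
Extremal problems for convex geometric hypergraphs and ordered hypergraphs,
\emph{Canad. J. Math.} 73 (2021); arXiv:1906.04575.

\bibitem{Gen}
J.~Geneson,
Linear extremal bounds for a family of forbidden $0$-$1$ matrices,
arXiv:2607.16463 (2026).

\bibitem{GP}
J.~Geneson and S.~Pettie,
Classification of forbidden 0--1 patterns by their extremal function,
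arXiv:2611.23333 (2026).

\bibitem{GL}
L.~Gishboliner and X.~Li,
Extremal numbers of acyclic matrices,
arXiv:2609.20726 (2026).

\bibitem{KTTW}
D.~Kor\'andi, G.~Tardos, I.~Tomon and C.~Weidert,
On the Tur\'an number of ordered forests,
\emph{J. Combin. Theory Ser. A} 165 (2019), 32--43.

\bibitem{KT}
G.~Kucheriya and G.~Tardos,
A characterization of edge-ordered graphs with almost linear extremal
functions,
\emph{Combinatorica} 43 (2023).

\bibitem{MT}
A.~Marcus and G.~Tardos,
Excluded permutation matrices and the Stanley--Wilf conjecture,
\emph{J. Combin. Theory Ser. A} 107 (2004), 153--160.

\bibitem{PaT}
J.~Pach and G.~Tardos,
Forbidden paths and cycles in ordered graphs and matrices,
\emph{Israel J. Math.} 155 (2006), 359--380.

\bibitem{Pet}
S.~Pettie,
Degrees of nonlinearity in forbidden 0--1 matrix problems,
\emph{Discrete Math.} 311 (2011), 2396--2410.

\bibitem{PeT}
S.~Pettie and G.~Tardos,
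A refutation of the Pach--Tardos conjecture for 0--1 matrices,
\emph{Combinatorica} 45 (2025), Paper No.~59; arXiv:2407.02638.

\end{thebibliography}

\end{document}
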